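\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

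\title{Free zeros and saturated orbit closures in strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $\GL^+(2,\R)$-orbit closures that are saturated for the absolute period foliation in every stratum with a zero of order $k$ and at least $2k+3$ zeros. Six zeros suffice once the genus is large in terms of $k$. The only such orbit closures are stratum components and loci of branched covers. When the stratum is connected, this determines the closure of the absolute period leaf through every primitive holomorphic $1$-form. The proof needs only two zeros that can be moved freely, and is based on the Laurent expansions of holomorphic $1$-forms at these zeros.
\end{abstract}

\maketitle

\section{Introduction}

The holomorphic $1$-forms $(X,\om)$ of genus $g$ with $n$ distinct zeros of prescribed orders make up a {\em stratum} $\Om\cM_g(k_1,\dots,k_n)$. The group $\GL^+(2,\R)$ acts on each stratum, and its orbit closures are algebraic varieties that are linear in period coordinates \cite{EM}, \cite{EMM}, \cite{Fil:splitting}. When $n \geq 2$, one can also move the zeros relative to each other without changing the integrals of $\om$ over closed loops. These deformations sweep out the leaves of the {\em absolute period foliation}, which have complex dimension $n-1$.

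An orbit closure is {\em saturated} if it is a union of leaves. Saturated orbit closures trap the leaves that they meet, so they must be understood before the closures of leaves can be listed. In the principal stratum, where all zeros are simple, both classifications are due to Calsamiglia, Deroin and Francaviglia \cite{CDF}. Winsor \cite{Win:saturated} gave a second proof, which begins with the orbit closures. In this paper we classify saturated orbit closures in every stratum whose smallest zero is not too large.

The expected examples come from covers. A holomorphic $1$-form of genus at least $2$ is {\em primitive} if it is not a pullback under a holomorphic map of degree greater than $1$. An orbit closure is {\em primitive} if it contains a primitive form. Let $\cN$ be a saturated orbit closure in a stratum of genus at least $1$, where saturation is vacuous if there are fewer than two zeros. Consider the branched covers $X \to Y$ of forms $(Y,\eta) \in \cN$ that are totally ramified over the zeros of $\eta$ and have at most one ramification point in every other fiber. The closure of an irreducible component of the resulting set of pullbacks in a stratum is a saturated orbit closure. We call it a {\em covering locus over $\cN$}.

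\begin{thm} \label{thm:sat}
Consider a stratum of genus $g$ with $n$ zeros, one of which has order $k$. Suppose that
\begin{enumerate}
\item $n \geq 2k+3$, or
\item $n \geq 6$ and $g \geq 20(k+1)^5$.
\end{enumerate}
Then every saturated orbit closure in this stratum is a connected component of the stratum or a covering locus.
\end{thm}

The first condition holds for the smallest zero whenever $n \geq 1 + 2\sqrt{g}$. By the second, for each $k$ only finitely many strata with at least six zeros and a zero of order $k$ are left out. There is no assumption on the rank or the field of definition.

Winsor \cite{Win:isoperiodic} recently determined the closures of leaves in connected strata outside of a proper subvariety. Theorem \ref{thm:sat} shows that this subvariety consists of covers. Let $\Per(\om)$ be the group of absolute periods of $\om$. For a stratum $\cC$, a number $a > 0$ and a closed subgroup $\Lam \subset \C$, let $\cC_a^\Lam$ be the set of forms in $\cC$ of area $a$ for which $\Per(\om)$ lies in $\Lam$ and meets every connected component of $\Lam$.

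\begin{thm} \label{thm:closures}
Let $\cC$ be a connected stratum as in Theorem \ref{thm:sat}. Let $(X,\om) \in \cC$ be any primitive form, let $a$ be its area, and let $\Lam$ be the closure of $\Per(\om)$. Then the closure of the leaf through $(X,\om)$ is a connected component of $\cC_a^\Lam$.
\end{thm}

Both theorems follow from a statement about arbitrary orbit closures. A zero is {\em free} for an orbit closure $\cM$ if one remains in $\cM$ upon moving this zero while fixing the absolute periods and the relative positions of the other zeros. Thus $\cM$ is saturated exactly when all of the zeros are free.

\begin{thm} \label{thm:free}
Let $\cM$ be a primitive orbit closure of genus $g$ with two free zeros, of orders $k \leq l$. If
\[
g > \min\left\{ (k+1)\,l, \ \ 2l + 4(k+1)^5 \right\},
\]
then $\cM$ is a connected component of a stratum.
\end{thm}

For $k = l = 1$ the inequality reads $g \geq 3$. This recovers the classification in the principal stratum, and is sharp because of the eigenform loci in genus $2$ \cite{McM}. Some restriction on the orders is needed in every genus. Indeed, the holonomy double covers of quadratic differentials with one zero of even order and some simple poles give saturated orbit closures in $\Om\cM_g(g-1,g-1)$. We do not settle the classification in strata with few zeros, all of large order.

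We now describe the proof of Theorem \ref{thm:free}. By work of Filip and of Mirzakhani and Wright, it is enough to rule out a splitting of the Hodge structure on $H^1(X)$ over $\cM$. Write holomorphic $1$-forms as $f\om$. At a free zero, the polar parts of the functions $f$ from the two summands are orthogonal under the residue pairing, so neither summand realizes all polar parts. We enlarge the space of Laurent expansions from one summand by repeatedly applying the derivative along the motion of this zero, and its inverse. If the polar parts at the two free zeros are independent, the enlarged space does not change when the second zero moves. The Ax--Schanuel theorem shows that this motion is Zariski dense in $\cM$. The space is therefore constant, and rescaling $\om$ shows that it is spanned by monomials. As a result, an entire residue class of exponents is missing from the expansions, which can only happen on a cover.

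What remains is the independence of the polar parts. This is a Brill--Noether statement about the generic surface in an unknown orbit closure. We prove it in two ways, which account for the two terms in the minimum.

Section \ref{sec:leaf} deduces Theorems \ref{thm:sat} and \ref{thm:closures} from Theorem \ref{thm:free}. Section \ref{sec:background} states the results that we quote. Section \ref{sec:free} carries out the argument above, and Section \ref{sec:BN} proves the independence. \\

\paragraph{\bf Notes and references.} The closest earlier results are those of \cite{CDF} and \cite{Win:saturated} on the principal stratum. The latter also shows, using cylinder deformations, that an orbit closure with a free pair of pants is a stratum component. Our proof does not use cylinders. Saturated orbit closures are also understood in genus $2$ \cite{McM}, and related classifications appear in \cite{Api} for hyperelliptic components and in \cite{Ygo} for genus $3$. Orbit closures of rank at least $g/2+1$ are classified in \cite{MW} and \cite{AW:highrank}. Yang \cite{Yan} bounds the rel of orbit closures of rank less than $g$, which gives another proof for the principal stratum. The rank $2$ examples in \cite{Con} show that deformations fixing the absolute periods do not by themselves force an orbit closure to come from a stratum.

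Several of our ingredients have precedents. Lemma \ref{lem:classes} is a case of the algebraic independence of solutions of autonomous differential equations \cite{HI}, \cite{NPT}, and we include a short proof. The residue computation in Lemma \ref{lem:rauch} is Rauch's variational formula. Inverting a derivative on Laurent series, as in Lemma \ref{lem:key}, is modeled on the microlocalization of Brieskorn lattices in singularity theory. The functional transcendence of period coordinates was proposed by Klingler and Lerer \cite{KL}, and we use it in the form proved by Bakker and Tsimerman \cite{BT}.

\section{Saturated orbit closures and leaf closures} \label{sec:leaf}

In this section we assume Theorem \ref{thm:free} and derive its consequences. We first identify the saturated orbit closures that are not primitive.

\begin{lem} \label{lem:cover}
A saturated orbit closure $\cM$ of genus at least $2$ that is not primitive is a covering locus over an orbit closure that is primitive or has genus $1$.
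\end{lem}

\begin{proof}
Each $(X,\om) \in \cM$ is a pullback under a map $\pi : X \to Y$, where $(Y,\eta)$ is primitive or a torus. There are countably many topological types of such maps, and each type defines a constructible subset of $\cM$. Hence $\pi$ varies in a family of constant topological type over a Zariski open subset of $\cM$. Let $\cN$ be the Zariski closure of the set of bases $(Y,\eta)$. It is irreducible and $\GL^+(2,\R)$-invariant, so it is an orbit closure by \cite{EMM}.

Since $\pi_* H_1(X;\Z)$ has finite index in $H_1(Y;\Z)$, the absolute periods of $\eta$ are constant along the leaves in $\cM$. If two zeros of $\om$ had the same image in $Y$, then a path joining them would project to a loop, and its period would be constant along the leaves. This is false, so each fiber of $\pi$ contains at most one zero. All ramification points, and all preimages of zeros of $\eta$, are zeros of $\om$. Therefore $\pi$ is branched as in the definition of a covering locus. Finally, moving a zero of $\om$ moves its image in $Y$. So $\cN$ is saturated, the remaining branch points can be moved arbitrarily, and $\cM$ is the closure of a full irreducible component of the set of such covers.
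\end{proof}

\begin{proof}
(of Theorem \ref{thm:sat}) We may assume that $k$ is the smallest order of a zero. Let $l$ be the next smallest, so that $l < 2g/(n-1)$. In case (1), this gives $(k+1)l < g$. In case (2), it gives $2l + 4(k+1)^5 < 4g/5 + g/5 = g$. A primitive saturated orbit closure is then a component by Theorem \ref{thm:free}, and any other is a covering locus by Lemma \ref{lem:cover}.
\end{proof}

\begin{proof}
(of Theorem \ref{thm:closures}) By Theorem 1.1 and Remark 1.2 in \cite{Win:isoperiodic}, the conclusion holds for all forms outside of a proper algebraic subvariety $\cV \subset \cC$ that is invariant under $\GL^+(2,\R)$ and is a union of leaves. The irreducible components of $\cV$ are saturated orbit closures. By Theorem \ref{thm:sat} they are covering loci, so $\cV$ contains no primitive form.
\end{proof}

When the orders of the zeros are bounded, the bases of the covering loci are controlled as well, and the classification reduces to finitely many strata.

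\begin{cor}
Let $\cM$ be a saturated orbit closure in a stratum whose zeros have order at most $q$. Then $\cM$ is a stratum component, or has genus at most $q(q+1)$, or is a covering locus over an orbit closure of one of these two kinds.
\end{cor}

\begin{proof}
The zeros of the base of a cover also have order at most $q$, so by Lemma \ref{lem:cover} we may assume that $\cM$ is primitive. If there is one zero, then $2g - 2 \leq q$. Otherwise Theorem \ref{thm:free} applies when $g > q(q+1)$.
\end{proof}

\section{Background on orbit closures} \label{sec:background}

Let $\cM$ be an orbit closure, and label the zeros by passing to a finite cover. Write $Z(\om)$ for the set of zeros. At a smooth point, the tangent space to $\cM$ is the complexification $T_\C$ of a flat subspace $T \subset H^1(X,Z(\om);\R)$ \cite{EM}, \cite{EMM}. Let $p$ be the projection to absolute cohomology, and let $V = p(T)$. The kernel of $p$ is the space of functions on $Z(\om)$ modulo constants. A zero is free when its indicator function lies in $T$.

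The subspace $V$ is symplectic \cite{AEM}, and the {\em rank} of $\cM$ is $\frac12 \dim V$. By Theorem 1.1 in \cite{MW}, an orbit closure of rank $g$ is a stratum component or a locus of hyperelliptic forms. In the hyperelliptic case, the involution acts on $T$ by $-1$.

The subspace $V$ is defined over a totally real number field \cite{Wri}, \cite{Fil:semisimple}. By \cite{Fil:semisimple}, its distinct Galois conjugates are pairwise orthogonal sub-variations of real Hodge structure of $H^1(X;\R)$. If the rank is $1$ and $V$ is defined over $\Q$, then $\cM$ consists of torus covers. When $\cM$ is primitive, we may therefore define
\[
U = \begin{cases} V & \text{if the rank is at least } 2, \\ \text{a Galois conjugate of $V$ other than $V$} & \text{if the rank is } 1. \end{cases}
\]
Let $U'$ be the symplectic complement of $U$. Then $H^1(X;\R) = U \oplus U'$ is a flat splitting of Hodge structures, and $U^{1,0}$ is not contained in $\C\om$. Since the Gauss--Manin connection has regular singularities, the summands are algebraic subbundles.

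By \cite{EFW}, which builds on \cite{Fil:zero} and \cite{Wri}, the Zariski closure of the monodromy group of $T$ is
\begin{equation} \label{eq:monodromy}
\Sp(V) \ltimes \Hom(V, T \cap \ker p).
\end{equation}

We will also use the uniqueness of primitive quotients \cite{Mol}, \cite{AW:marked}. If a holomorphic $1$-form is pulled back from primitive forms by two maps $\pi_1$ and $\pi_2$, then $\pi_2$ is the composition of $\pi_1$ with an isomorphism.

Lastly, let $S$ be a smooth irreducible variety carrying an admissible, graded-polarizable variation of integral mixed Hodge structure, such as $H^1(X,Z(\om);\Z)$. Let $G_S$ be the identity component of the Zariski closure of the monodromy group. By Andr\'e's theorem \cite{And}, $G_S$ is a normal subgroup of the generic Mumford--Tate group. In the algebraic bundle of frames, let $F$ be a leaf of the flat connection. Its Zariski closure $\overline{F}$ is a principal bundle over $S$ whose structure group has identity component $G_S(\C)$. The Ax--Schanuel theorem of \cite{BT} (see also \cite{BCFN}) implies the following.

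\begin{thm} \label{thm:AS}
If an irreducible analytic curve in $F$ has Zariski dense image in $S$, then its Zariski closure in $\overline{F}$ has dimension at least $\dim G_S + 1$.
\end{thm}

\section{Laurent expansions at free zeros} \label{sec:free}

For the rest of the paper, $\cM$ is a primitive orbit closure of genus $g$, and $z,y$ are distinct free zeros of orders $k,l$. \\

\paragraph{\bf The generic surface.} For a zero $w$, let $m_w$ be its order plus one. There are $m_w$ local coordinates $\zeta_w$ at $w$ such that $\om = d\xi_w$, where $\xi_w = \zeta_w^{m_w}$. Choose a smooth irreducible variety $B$, finite and \'etale over a Zariski open subset of $\cM$, which carries a family of surfaces $\cX \to B$ with labeled zeros and with a choice of each $\zeta_w$. Let
\[
K = \C(B), \qquad L = \C(\cX).
\]
Then $L$ is the function field of a curve of genus $g$ over $K$, and each $f \in L$ has an expansion in $K((\zeta_w))$. For a divisor $A$ on this curve, $\cL(A)$ denotes the $K$-vector space of functions with poles bounded by $A$.

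The complement of the zeros in $\cX$ is a space of holomorphic $1$-forms with one marked point, so it has period coordinates. We use three kinds of vector fields on it. The field $D$ moves the marked point, so that $df = (Df)\om$ on each surface. For a free zero $w$, the field $\nabla_w$ moves $w$ relative to the marked point and the other zeros. Both fix the absolute periods. The field $\Theta$ rescales $\om$, and fixes the Riemann surface and the marked point. These fields correspond to algebraic sections of relative de Rham cohomology, so they are derivations of $L$. They preserve $K$, and we write $\partial_w$ for the restriction of $\nabla_w$ to $K$.

In period coordinates, $D$ and $\nabla_w$ are constant and $\Theta$ is the Euler field. Hence $[\nabla_z,\nabla_y] = 0$ and $[\Theta,\nabla_w] = -\nabla_w$. If $f = \sum c_j \zeta_u^j$ is the expansion at a zero $u$, then $Df = df/d\xi_u$, and
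\begin{equation} \label{eq:local}
\nabla_w f = \sum_j (\partial_w c_j)\zeta_u^j - \delta_{uw} Df, \qquad
\Theta f = \sum_j \Big(\Theta c_j + \frac{j}{m_u} c_j\Big)\zeta_u^j .
\end{equation}
In particular, $\nabla_w$ creates no poles, and raises no pole orders at zeros, except at $w$.

Primitivity enters through the following lemma.

\begin{lem} \label{lem:classes}
Let $f \in L \setminus K$, and let $w$ be a zero. Every residue class modulo $m_w$ contains an exponent that occurs in the expansion of $f$ in $\zeta_w$.
\end{lem}

\begin{proof}
The covers of each degree form a closed subvariety of the stratum, so a very general form in $\cM$ is primitive. We may thus specialize to a primitive $(X,\om)$ on which $f$ is not constant. Let $m = m_w$, let $\eps = e^{2\pi i/m}$, and let $x(\zeta) \in X$ be the point with coordinate $\zeta_w = \zeta$. Let $Z \subset X^m$ be the Zariski closure of the curve
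\[
\zeta \mapsto \big(x(\eps\zeta), x(\eps^2\zeta), \dots, x(\eps^m\zeta)\big).
\]
A missing residue class would give a linear relation among the functions $f(x(\eps^i\zeta))$. So it is enough to prove that $Z = X^m$.

Suppose not, and choose a minimal set of indices $I$ for which the projection $Z_I \subset X^I$ is a proper subvariety. Then $|I| \geq 2$, and $Z_I$ is an irreducible hypersurface that dominates every smaller product. The pullbacks $\om_i$ of $\om$ to $Z_I$ satisfy a relation $\sum_{i \in I} a_i\om_i = 0$ over $\C(Z_I)$. It is unique once we normalize one coefficient to be $1$, and no $a_i$ is zero. The diagonal vector field $(D,\dots,D)$ is tangent to our curve, hence to $Z_I$, and it preserves each $\om_i$. By uniqueness, it annihilates each $a_i$. The $a_i$ are then constant along a Zariski dense curve, so they are constants.

Choose distinct $i,j \in I$, and fix general values of the other coordinates in $I$. This gives a curve in $X \times X$ on which $a_i\om_i = -a_j\om_j$. By the uniqueness of primitive quotients, each component of this curve is the graph of an automorphism of $X$. If $|I| \geq 3$, these curves sweep out a dense subset of $X \times X$, although $X$ has only finitely many automorphisms. If $|I| = 2$, evaluating the relation on the diagonal vector field gives $a_i = -a_j$. Then $Z_I$ is the graph of a nontrivial automorphism preserving $\om$, which contradicts primitivity.
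\end{proof}

\paragraph{\bf Polar parts.} Let $H$ be the $g$-dimensional $K$-vector space of $f \in L$ such that $f\om$ is holomorphic. The splitting from Section \ref{sec:background} gives
\[
H = H_U \oplus H_{U'}, \qquad H_U \not\subset K,
\]
and $\Theta$ preserves both summands. For a zero $w$, let $E_w$ be the $K$-span of $\zeta_w^{-1},\dots,\zeta_w^{-(m_w-1)}$, and let $\psi_w : H \to E_w$ send a function to its polar part. The pairing
\[
\langle f,f' \rangle_w = \Res_w (ff'\om)
\]
on $H$ depends only on the polar parts, and is nondegenerate on $E_w$.

\begin{lem} \label{lem:rauch}
Let $w$ be a free zero, and let $A$ be $H_U$ or $H_{U'}$.
\begin{enumerate}
\item If $f \in H$ and $\psi_w f = 0$, then $\nabla_w f \in H$. If also $f \in A$, then $\nabla_w f \in A$.
\item If $\psi_w(A) = 0$, then $A \subset K$.
\item The subspaces $\psi_w(H_U)$ and $\psi_w(H_{U'})$ are orthogonal.
\end{enumerate}
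\end{lem}

\begin{proof}
Let $f \in H$. By (\ref{eq:local}), the form $(\nabla_w f)\om$ is holomorphic away from $w$, and differs from $-df$ by a holomorphic form near $w$. Moving $w$ does not change the flat structure near a closed curve avoiding the zeros. So we may differentiate periods under the integral sign, and the class of $(\nabla_w f)\om$ is the Gauss--Manin derivative of $[f\om]$ along $\partial_w$. If $f$ has no pole at $w$, this form is holomorphic. Since $U$ and $U'$ are flat, (1) follows.

If $\psi_w(A) = 0$, then $\nabla_w$ preserves $A$ by (1). If $f \in A \setminus K$, then by Lemma \ref{lem:classes} its expansion has a least exponent not divisible by $m_w$. Each application of $\nabla_w$ lowers this exponent by $m_w$, so a pole eventually appears. This proves (2).

For $f,f' \in H$, the reciprocity law for differentials of the second kind gives
\begin{equation} \label{eq:rauch}
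[(\nabla_w f)\om] \cdot [f'\om] = \pm 2\pi i \, \langle f,f' \rangle_w .
\end{equation}
The left side vanishes when $f \in H_U$ and $f' \in H_{U'}$, which proves (3).
\end{proof}

Next we show that the motion of a free zero is Zariski dense.

\begin{lem} \label{lem:dense}
Let $w$ be a free zero with $\psi_w(H) = E_w$. If $c \in K$ and $\partial_w c = 0$, then $c \in \C$.
\end{lem}

\begin{proof}
The orthogonal subspaces $\psi_w(H_U)$ and $\psi_w(H_{U'})$ span $E_w$, so both are nondegenerate. The first is nonzero by Lemma \ref{lem:rauch}(2). Hence $\langle f,f' \rangle_w \neq 0$ for some $f,f' \in H_U$.

Take a germ of an integral curve of $\partial_w$ through a very general point of $B$, and let $S$ be the smooth locus of its Zariski closure. The function $c$ is constant on $S$, so it suffices to prove that $\dim S = \dim B$. We use the variation $H^1(X,Z(\om);\Z)$.

By (\ref{eq:rauch}), the bundle $U^{1,0}$ is not flat over $S$. By Deligne's theorem of the fixed part \cite{Del}, $G_S$ acts nontrivially on $U$. Since $G_S$ is defined over $\Q$, it also acts nontrivially on $V$. The varieties $S$ and $B$ have the same generic Mumford--Tate group, so $G_S$ is normal in $G_B$ by Andr\'e's theorem. A connected normal subgroup of (\ref{eq:monodromy}) that acts nontrivially on $V$ surjects onto $\Sp(V)$. Taking commutators shows that it also contains $\Hom(V,T \cap \ker p)$. Since $p[\om] \neq 0$, the complex Lie algebra $\mathfrak{g}$ of $G_S$ therefore satisfies
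\[
\mathfrak{g} \cdot [\om] = T_\C
\]
at every point of $S$.

Let $F$ and $\overline{F}$ be as in Theorem \ref{thm:AS}. Taking the coordinates of $[\om]$ in a frame defines an algebraic map $\Phi$ from $\overline{F}$ to a fixed copy of $T_\C$. On $F$, this map is given by period coordinates. By the previous paragraph, $\Phi$ is a submersion, already along the fibers of $\overline{F} \to S$. Lift our integral curve to $F$. Its image under $\Phi$ lies in an affine line, so its Zariski closure has dimension at most
\[
\dim \overline{F} - \dim T_\C + 1 = \dim S + \dim G_S - \dim B + 1 .
\]
Theorem \ref{thm:AS} now gives $\dim S \geq \dim B$.
\end{proof}

The next lemma is the central step of the proof.

\begin{lem} \label{lem:key}
Suppose that the kernel of $\partial_z$ on $K$ is $\C$. Let $A' \subset A \subset H$ be $K$-subspaces such that
\begin{enumerate}
\item $\Theta A \subset A$,
\item $\nabla_y (A \cap \ker \psi_y) \subset A$,
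\item $\nabla_z A' \subset A$ and $\psi_y(A') = \psi_y(A)$.
\end{enumerate}
Then $\psi_y(A) = E_y$ or $A \subset K$.
\end{lem}

\begin{proof}
Write $\zeta = \zeta_y$ and $m = m_y$. Let
\[
\cE = K((\zeta)) / K((\zeta^m)),
\]
which we identify with the space of Laurent series having no exponent divisible by $m$. By (\ref{eq:local}), the operators $\Theta$, $\nabla_z$ and $\nabla = \nabla_y$ act on $\cE$, and $\nabla_z$ acts by applying $\partial_z$ to the coefficients. The operator $\nabla = \partial_y - D$ lowers the order of every nonzero element of $\cE$ by exactly $m$. It is therefore injective, and it is surjective by successive approximation. We use the same letters for elements of $A$ and their images in $\cE$.

Let $J \subset \{-l,\dots,-1\}$ be the set of negative orders at $y$ of elements of $A$, so that $|J| = \dim \psi_y(A)$. By (3), for each $j \in J$ there is $f_j \in A'$ of order $j$. The series $\nabla^i f_j$, for $i \in \Z$ and $j \in J$, have distinct orders $j - im$. Let $P \subset \cE$ be the closure of their $K$-span in the $\zeta$-adic topology. The orders of the nonzero elements of $P$ are exactly the integers in $J + m\Z$. The Leibniz rule gives $\nabla P \subset P$, and successive approximation then gives $\nabla P = P$.

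We claim that $A \subset P$. Given $f \in A$, subtract a $K$-linear combination of the $f_j$ to remove its pole at $y$. By (2), $\nabla$ sends the difference into $A$. Hence $A \subset P + \nabla^{-1}A$, and by iteration $A \subset P + \nabla^{-N}A$ for all $N$. The elements of $\nabla^{-N}A$ have order at least $Nm - l$. Since $P$ is closed, the claim follows.

By (1), (3) and the claim, $\Theta f_j$ and $\nabla_z f_j$ lie in $P$. We have $\nabla_z\nabla^i = \nabla^i\nabla_z$ and $\Theta\nabla^i = \nabla^i(\Theta - i)$, so both $\nabla_z$ and $\Theta$ preserve $P$.

For each $e \in J + m\Z$, eliminating terms one at a time produces an element of $P$ of the form
\[
p_e = \zeta^e + \sum_{i > e, \ i \notin J + m\Z} c_{i}\, \zeta^i .
\]
An element of $P$ with no exponent in $J + m\Z$ is zero. This applies to $\nabla_z p_e$, so $\partial_z c_i = 0$, and hence $c_i \in \C$. It then applies to
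\[
\Theta p_e - \frac{e}{m}\, p_e = \sum_i \frac{i-e}{m}\, c_i\, \zeta^i ,
\]
so $p_e = \zeta^e$. The $p_e$ span a dense subspace of $P$. Consequently, all exponents of all elements of $A$ lie in $(J \cup \{0\}) + m\Z$. If $\psi_y(A) \neq E_y$, then a residue class is missing, and $A \subset K$ by Lemma \ref{lem:classes}.
\end{proof}

We can now reduce Theorem \ref{thm:free} to a question about the generic Riemann surface. By Riemann--Roch, $\cL(kz) = K$ if and only if $\psi_z(H) = E_z$. Likewise, $\cL(kz+ly) = K$ if and only if $(\psi_z,\psi_y) : H \to E_z \oplus E_y$ is surjective.

\begin{thm} \label{thm:criterion}
If $\cL(kz + ly) = K$, then $\cM$ is a connected component of a stratum.
\end{thm}

\begin{proof}
By Lemma \ref{lem:dense}, the kernel of $\partial_z$ is $\C$. For $w = z,y$, Lemma \ref{lem:rauch}(3) gives
\[
E_w = \psi_w(H_U) \oplus \psi_w(H_{U'}).
\]
Since $H$ surjects onto $E_z \oplus E_y$, it follows that $H_U$ surjects onto $\psi_z(H_U) \oplus \psi_y(H_U)$. Together with Lemma \ref{lem:rauch}(1), this shows that Lemma \ref{lem:key} applies to $A = H_U$ and $A' = H_U \cap \ker \psi_z$. Since $H_U \not\subset K$, we get $\psi_y(H_U) = E_y$. Therefore $\psi_y(H_{U'}) = 0$, and $H_{U'} \subset K$ by Lemma \ref{lem:rauch}(2).

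There must be a third zero, since otherwise $\cL(kz+ly) = H$. In particular, $g \geq 3$. If the rank were $1$, then $H_{U'}$ would have dimension $g - 1 \geq 2$, which is impossible. So $U = V$ and $K \subset H_U$. Hence $H_{U'} = 0$, and $\cM$ has rank $g$.

By \cite{MW}, it remains to rule out a hyperelliptic locus. There the involution $\iota$ would negate the indicator function of $z$ modulo constants. This would force $Z(\om) = \{z,\iota z\}$, whereas there are at least three zeros.
\end{proof}

\section{Functions with poles at free zeros} \label{sec:BN}

We now verify the hypothesis of Theorem \ref{thm:criterion}. In this section we write $m = k+1$, $\zeta = \zeta_z$, $\xi = \zeta^m$ and $\nabla = \nabla_z$. A function with few poles on the generic surface can be differentiated by $\nabla$ to produce many more. We begin with a single zero.

\begin{lem} \label{lem:one}
If $g > k(k-1)$, then $\cL(kz) = K$.
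\end{lem}

\begin{proof}
Suppose $h \in \cL(kz)$ has a pole of order $d \geq 1$. By (\ref{eq:local}), the function $h_j = \nabla^j h$ has a pole of order $d + jm$ at $z$ and no other pole. Let $L_j = K(h_0,\dots,h_j)$. Since $[L:L_0] = d$, there is a least $r$ with $L_{r+1} = L_r$, and $\nabla$ preserves $L_r$.

We claim that $L_r = L$. The only pole of $h$ is $z$, so $L/L_0$ is totally ramified at $z$. Thus $K((\zeta))$ is a cyclic extension of degree $[L:L_r]$ of the completion of $L_r$. Let $\sigma$ generate its Galois group. A derivation extends uniquely to a finite extension, so $\sigma$ commutes with $\nabla$. From $\nabla\xi = -1$ we get $\nabla(\sigma\xi - \xi) = 0$. But $\nabla$ does not annihilate any nonzero series of positive order, since it lowers the order by exactly $m$. So $\sigma\xi = \xi$, and $\sigma$ multiplies $\zeta$ by an $m$-th root of unity. Since $\sigma h = h$, Lemma \ref{lem:classes} shows that this root is $1$, which proves the claim.

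Let $g_j$ be the genus of $L_j$, let $n_j = [L:L_j]$, and let $e_j = [L_j : L_{j-1}]$. Then $e_j \geq 2$ for $1 \leq j \leq r$, and $e_1 \cdots e_r = d$. Let $Q$ be the minimal polynomial of $h_j$ over $L_{j-1}$. As an element of $L_j$, the function $Q'(h_j)$ has a pole of order at most $(e_j-1)(d+jm)/n_j$ at the place below $z$. Away from this place it is regular, and is divisible by the different of $L_j/L_{j-1}$. The place below $z$ contributes $e_j - 1$ to the different. The Riemann--Hurwitz formula therefore gives
\[
n_j(2g_j - 1) \leq n_{j-1}(2g_{j-1} - 1) + (e_j - 1)(d + jm).
\]
Now $d + jm \leq j(d+m) \leq e_1 \cdots e_{j-1}(d+m)$. Summing over $j$ and using $g_0 = 0$, we obtain
\[
2g - 1 \leq -d + (d-1)(d+m).
\]
Thus $2g \leq (d-1)(d+k) \leq 2k(k-1)$, a contradiction.
\end{proof}

To pass from one zero to two, we apply Lemma \ref{lem:key} to spaces of forms vanishing to high order at $z$.

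\begin{lem} \label{lem:product}
If $k \leq l$ and $g > (k+1)l$, then $\cL(kz+ly) = K$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:one}, $\psi_z(H) = E_z$. By Lemma \ref{lem:dense}, the kernel of $\partial_z$ is then $\C$. For $j \geq 1$, let
\[
A_j = \{ f \in H : \ord_z f \geq (j-1)m \}.
\]
Since $A_1 = \ker \psi_z$, we must show that $\psi_y(A_1) = E_y$. Suppose not. Then the $l+1$ spaces
\[
\psi_y(A_1) \supset \psi_y(A_2) \supset \dots \supset \psi_y(A_{l+1})
\]
have dimension at most $l - 1$, so $\psi_y(A_j) = \psi_y(A_{j+1})$ for some $j \leq l$. By (\ref{eq:local}) and Lemma \ref{lem:rauch}(1), the pair $A = A_j$, $A' = A_{j+1}$ satisfies the hypotheses of Lemma \ref{lem:key}. Hence $A_j \subset K$. This is a contradiction, since
\[
\dim A_j \geq g - k - (l-1)m = g - lm + 1 \geq 2 . \qedhere
\]
\end{proof}

Our second argument allows the order of $y$ to be almost $g/2$. It applies the residue theorem to products of two derivatives.

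\begin{lem} \label{lem:sum}
If $g > 2l + 4m^5$, then $\cL(kz+ly) = K$.
\end{lem}

\begin{proof}
Here we write expansions at $z$ in powers of $\xi$, so exponents lie in $\frac1m\Z$. Let $s = m^4$, and let $(a)_j = a(a-1)\cdots(a-j+1)$.

Suppose $h \in \cL(kz+ly) \setminus K$. The exponents of $h$ exceed $-1$. So those of $\nabla^i h$ exceed $-i-1$, and none of them is a negative integer. The least nonintegral exponents of the functions $\nabla^i h$ exist by Lemma \ref{lem:classes}, and are distinct. Hence no nontrivial $K$-linear combination of these functions lies in $K$. Choose a nontrivial combination
\[
\varphi = \sum_a \varphi_a \xi^a
\]
of $h,\nabla h,\dots,\nabla^s h$ in which the coefficients of $\xi^0,\dots,\xi^{s-1}$ vanish. All exponents of $\varphi$ exceed $-s-1$, and its integral exponents are at least $s$.

Since $g > 2l + k + (3s+1)m$, there is a nonzero $f = \sum_c f_c\xi^c \in H$ whose exponents are at least $3s+1$ and such that $f\om$ vanishes to order at least $2l$ at $y$. Apart from $z$, each $\nabla^i\varphi$ can only have a pole at $y$, of order at most $l$. The residue theorem gives
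\begin{equation} \label{eq:residue}
\Res_z \big( \nabla^i\varphi \cdot \nabla^j\varphi \cdot f\om \big) = 0 \qquad \text{for all } i,j \geq 0 .
\end{equation}

Consider the triples $(a,b,c)$ such that $\varphi_a\varphi_b f_c \neq 0$, the sum $a+b+c$ is an integer, and $a,b$ are not both integers. Such triples exist by Lemma \ref{lem:classes}. Let $N$ be the least value of $a+b+c+1$ among them, and call a triple {\em minimal} if it attains this value. Our bounds on the exponents give $N > s$. In a minimal triple, each entry is the least exponent of $\varphi$ or $f$ in its class modulo $\Z$.

We evaluate (\ref{eq:residue}) for $i = N-j$ and $0 \leq j < s$. Expand the powers of $\nabla = \partial_z - D$, noting that $\partial_z$ creates no new exponents. Exponents $a,b,c$ contribute to the residue only when $D$ is applied a total of $a+b+c+1$ times to $\xi^a$ and $\xi^b$. If $a$ and $b$ are both integers, then they are nonnegative and $c \geq 0$, so one of these two powers is annihilated. Otherwise $a+b+c+1 \geq N$, so the triple is minimal and all $N$ derivatives are $D$. We conclude that
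\begin{equation} \label{eq:relation}
\sum_{(a,b,c) \text{ minimal}} \varphi_a\varphi_b f_c \, (a)_{N-j}\,(b)_j = 0 \qquad \text{for } 0 \leq j < s .
\end{equation}
If $a$ is an integer, then $N - j - a = b + c + 1 - j > 0$, so the corresponding term vanishes. Let $t$ be the number of minimal triples with $a \notin \Z$. We have $t \leq m^2$, and $t \geq 1$ by the symmetry between $a$ and $b$. We will contradict (\ref{eq:relation}) by showing that the $t$ remaining sequences are linearly independent.

For each of these triples, the sequence $u(j) = (-1)^j (a)_{N-j}(b)_j$ has no zero for $0 \leq j < s$, because $b \notin \Z$ or $b \geq s$. It satisfies $u(j+1) = R(j)u(j)$, where
\[
R(x) = \frac{x-b}{x-b-c}, \qquad b + c \notin \Z .
\]
Let $\Delta(x)$ be the $t \times t$ determinant with one column for each triple, whose entries are $R(x)R(x+1)\cdots R(x+i-1)$ for $0 \leq i < t$. By (\ref{eq:relation}), $\Delta$ vanishes at $x = 0,1,\dots,s-t$. Clearing denominators turns $\Delta$ into a polynomial of degree at most $t(t-1) \leq s-t$. So $\Delta$ vanishes identically.

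On the other hand, let $G_c(x) = \Gamma(x)/\Gamma(x-c)$, so that $R(x) = G_c(x+1-b)/G_c(x-b)$. Up to a nonzero factor, $\Delta(x)$ is the Casoratian
\[
\det \big( G_c(x+i-b) \big)
\]
of the $t$ functions $G_c(x-b)$. As $x \to +\infty$, the function $G_c$ has an asymptotic expansion in $x^c, x^{c-1}, \dots$ with leading term $x^c$. Suppose a given $c$ occurs in $q$ of our triples. These have distinct values of $b$, and $q \leq m \leq c$. By Taylor expansion in $b$ and the Vandermonde determinant, the span of the $q$ functions $G_c(x-b)$ has a basis with leading terms $x^c,x^{c-1},\dots,x^{c-q+1}$. Distinct values of $c$ are distinct modulo $\Z$. So the span of all $t$ functions has a basis with leading terms $x^{e_1},\dots,x^{e_t}$, where the $e_\nu$ are distinct. Replacing the rows by successive differences, we see that the Casoratian of this basis is asymptotic to
\[
\det\big( (e_\nu)_i \big) \, x^{e_1 + \dots + e_t - t(t-1)/2} .
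\]
The coefficient is a nonzero Vandermonde determinant, which is a contradiction.
\end{proof}

\begin{proof}
(of Theorem \ref{thm:free}) Let $z,y$ be the two free zeros. By Lemma \ref{lem:product} or Lemma \ref{lem:sum}, we have $\cL(kz+ly) = K$. Theorem \ref{thm:criterion} completes the proof.
\end{proof}

\begin{rmk}
By semicontinuity, Theorem \ref{thm:criterion} applies as soon as a single surface in $\cM$ has no nonconstant function with poles bounded by $kz + ly$. By Riemann--Roch, this requires $k + l \leq g$. The two smallest zeros satisfy this inequality in every stratum with at least four zeros. We do not know whether the Brill--Noether condition itself holds for every primitive saturated orbit closure in these strata. If it does, the conclusion of Theorem \ref{thm:sat} holds whenever $n \geq 4$.
\end{rmk}

\end{document}
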